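\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb R}

\begin{document}
\begin{center}
{\LARGE The critical index of Riesz means\\[.15cm] on compact manifolds}\\[.4cm]
{(Claude. Autonomous unpublished manuscript)}
\end{center}

\bigskip\noindent
{\bf Abstract.} The critical index for $L^p$ Riesz summability of eigenfunction expansions is determined, for all $p$, on every compact surface with a hyperbolic closed geodesic. The same is done in every dimension for hyperbolic manifolds and for certain ellipsoids arbitrarily close to the sphere. The index is not the one known from ultraspherical expansions. In particular, the Carleson--Sj\"olin theorem fails on generic surfaces, and the range of $p$ in Sogge's summability theorem is best possible. The sharp smoothness in H\"ormander's multiplier condition follows. On complex and quaternionic projective spaces, using the recent local smoothing theorem, we find the exact interval of $p$ in which the means of all positive orders are bounded.

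\bigskip\noindent
{\bf AMS subject classifications.} 42B15, 42C10, 33C45, 35P10, 58J40

\section{Introduction}
For ultraspherical and Jacobi expansions it is well understood how smooth an $L^p$ multiplier has to be; see Bonami and Clerc \cite{BC}, and Gasper and Trebels \cite{GT}, where sufficient conditions are matched against necessary ones. These expansions describe the zonal functions on spheres and projective spaces. Behind them stands the question whether the same smoothness suffices for arbitrary functions, there and on other compact manifolds. Sogge gave a positive answer for the two--sphere \cite{So86} and, in a restricted range of $p$, for every manifold \cite{So87}. We show that this restriction cannot be removed in any dimension, and we find the correct answer for all $p$ on a large class of manifolds. The reason is that a bounded wave travelling on the stable manifold of a hyperbolic closed geodesic is compressed into a very thin tube within logarithmic time, and logarithmic times are too short to affect the order of summation. The main tool is Egorov's theorem, which is needed for one fixed time only. Projective spaces, where a different mechanism is at work, are treated in Sections 3 and 4.

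\medskip\noindent
We first fix the notation. Let $M$ be a smooth, connected, compact Riemannian manifold without boundary, of dimension $d\ge2$, and let $P=\sqrt{-\Delta}$. We write $\|\cdot\|_p$ both for the norm in $L^p(M)$ and for the operator norm on this space, and we always put
$$\nu=|1/p-1/2|,\qquad 1\le p\le\infty .$$
The Riesz means and their critical index are
$$S^\delta_\lambda=(1-P^2/\lambda^2)_+^\delta,\qquad
\delta_M(p)=\inf\{\delta>0:\ \sup_{\lambda>0}\|S^\delta_\lambda\|_p<\infty\}.$$
By duality $\delta_M(p)$ depends only on $\nu$. Set
$$\delta_0(p)=\max\Big\{d\nu-\frac12,\,0\Big\},\qquad
\delta_1(p)=\max\Big\{d\nu-\frac12,\,\frac{d-1}2\,\nu\Big\}.$$
The first number is the critical index of ultraspherical expansions with parameter $\alpha=d/2-1$, and it is the index in the Bochner--Riesz conjecture for $\R^d$. It is known that on every $M$
\begin{equation}\label{known}
\delta_0(p)\le\delta_M(p)\le\delta_1(p).
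\end{equation}
The lower bound follows from the Euclidean one by transplantation \cite{KST}. For $\nu\ge1/(d+1)$, where $\delta_0=\delta_1$, the upper bound is Sogge's theorem \cite{So87}; the remaining cases follow from it by Stein's interpolation with $p=2$.

A closed geodesic is called hyperbolic if its linearized Poincar\'e map has no eigenvalue of modulus one. Then $d-1$ of the eigenvalues lie outside the unit circle, and the others are their reciprocals. Our main result says that in the presence of such a geodesic the crude bound obtained by interpolation can be the true one.

\begin{theorem}\label{main}
Suppose that $M$ has a hyperbolic closed geodesic whose eigenvalues outside the unit circle have moduli in $[e^a,e^b]$, where $0<a\le b$.
\begin{itemize}
\item[a)] For $1\le p\le\infty$ one has
$$\delta_M(p)\ge\frac{a}{a+b}\,(d-1)\,\nu .$$
In particular $\delta_M(p)>0$ for every $p\ne2$.
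\item[b)] If $a=b$, as can always be arranged when $d=2$, then
$$\delta_M(p)=\delta_1(p),\qquad 1\le p\le\infty .$$
\end{itemize}
\end{theorem}

\noindent
The hypothesis is very often satisfied. Every metric on a surface of negative Euler characteristic has a hyperbolic closed geodesic (Katok \cite{Ka}). On any compact manifold the same is true for a set of smooth metrics which is open and dense in the $C^2$ topology (Contreras \cite{Co}). In constant negative curvature every closed geodesic is hyperbolic with $a=b$. On a triaxial ellipsoid the principal ellipse through the umbilics is hyperbolic \cite[Section 3.5]{Kl}. On the ellipsoid
\begin{equation}\label{ell}
\frac{x_0^2}{r_1^2}+\frac{x_1^2+\dots+x_{d-1}^2}{r_2^2}+\frac{x_d^2}{r_3^2}=1,\qquad 0<r_1<r_2<r_3,
\end{equation}
the linearized Poincar\'e map of the ellipse $x_1=\dots=x_{d-1}=0$ is, by symmetry, the direct sum of $d-1$ copies of the one for $d=2$, so again $a=b$.

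For general multipliers fix a nonzero $\chi\in C_c^\infty(0,\infty)$ and put
$$\|m\|_{(\mu)}=|m(0)|+\sup_{t>0}\|\chi\,m(t\,\cdot)\|_{H^\mu(\R)} .$$
Seeger and Sogge \cite{SS} proved, on every $M$, that
\begin{equation}\label{horm}
\|m(P)\|_p\le C\,\|m\|_{(\mu)}
\end{equation}
if $1<p<\infty$, $\nu\ge1/(d+1)$ and $\mu>d\nu$. Complex interpolation with the case $p=2$, $\mu>1/2$ (see \cite{CGT} for the spaces involved) gives (\ref{horm}) for $1<p<\infty$ and $\mu>1/2+\delta_1(p)$. On the other hand, the multipliers of the Riesz means of order $\delta>0$ are bounded in $\|\cdot\|_{(\mu)}$ when $\mu<1/2+\delta$. Together with Theorem \ref{main} these facts yield

\begin{corollary}\label{cor}
Let $M$ be a surface of negative Euler characteristic, a surface whose metric belongs to the open dense set just mentioned, a manifold of constant negative curvature, or one of the ellipsoids (\ref{ell}).
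\begin{itemize}
\item[a)] For $1\le p\le\infty$ the means $S^\delta_\lambda$ are uniformly bounded on $L^p(M)$ if $\delta>\delta_1(p)$, and they are not if $0<\delta<\delta_1(p)$.
\item[b)] For $1<p<\infty$, $p\neq2$, the inequality (\ref{horm}) holds if
$$\mu>\max\Big\{d\nu,\ \frac12+\frac{d-1}2\,\nu\Big\},$$
and it fails if $\mu$ is smaller than this number.
\end{itemize}
\end{corollary}

\noindent
{\bf Remarks} 1. For ultraspherical expansions the threshold corresponding to part b) is $\max\{d\nu,1/2\}$; see \cite[Corollary 1.2 a)]{GT}. On $L^4$ the Riesz means of every positive order are bounded for the plane \cite{CS} and for the round two--sphere \cite{So86}. On a triaxial ellipsoid, however close to the sphere, the critical index on $L^4$ is $1/8$.

\medskip\noindent
2. The earlier obstructions known to us concern waves travelling for a short time. For $d\ge3$ they were found by Minicozzi and Sogge \cite{MS}, and their relation to nonconstant curvature was clarified by Dai, Gong, Guo and Zhang \cite{DGGZ}. They do not occur for $d=2$. Nor can they show that the condition $\nu\ge1/(d+1)$ is sharp, since the short time estimates hold in a larger range \cite{GHI}. To our knowledge both of these questions were open.

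\medskip\noindent
3. Concentration on a hyperbolic closed geodesic over logarithmic times is familiar from the construction of quasimodes; see Colin de Verdi\`ere and Parisse \cite{CP}, Brooks \cite{Br}, and Eswarathasan and Nonnenmacher \cite{EN}. What we need is a wave which is bounded at one time and concentrated at another. The device of quantizing defining functions of the stable and unstable manifolds appears in Dyatlov \cite{Dy}.

\medskip\noindent
4. We do not discuss the order $\delta=\delta_1(p)$ itself. For $d\ge3$ and $a<b$ we do not know whether the lower bound in Theorem \ref{main} a) can always be raised to $\delta_1(p)$.

\section{Proof of Theorem 1.1}
Part b) follows from part a) and (\ref{known}). In part a) we may assume $2<p\le\infty$. For $\lambda\ge1$ put
$$h=1/\lambda,\qquad H=(h^2P^2-1)/2,\qquad\text{so that}\quad H/h=(P^2-\lambda^2)/2\lambda .$$
We begin with the usual subordination of smooth multipliers to Riesz means.

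\begin{lemma}\label{sub}
Let $\delta>0$, $N=[\delta]+2$, and assume $\sup_\lambda\|S_\lambda^\delta\|_p<\infty$. If $G\in C^\infty(\R)$ is supported in $[-A,A]$, then
$$\|G(H/h)\|_p\le C_A\,h^{-\delta}\,\|G\|_{C^N}.$$
\end{lemma}

\noindent{\bf Proof.} The Weyl derivative of order $\delta+1$,
$$G^{(\delta+1)}(u)=\frac{(-1)^N}{\Gamma(N-\delta-1)}\int_u^\infty(v-u)^{N-\delta-2}G^{(N)}(v)\,dv,$$
vanishes for $u>A$. It is bounded by $C_A\|G\|_{C^N}(1+|u|)^{-\delta-2}$, as one sees for $u<-A-1$ by integrating by parts. Moreover
$$G(\tau)=\frac1{\Gamma(\delta+1)}\int(u-\tau)_+^\delta\,G^{(\delta+1)}(u)\,du .$$
Now $(u-H/h)_+^\delta=(\Lambda^2/2\lambda)^\delta S^\delta_\Lambda$ if $\Lambda^2:=\lambda^2+2\lambda u>0$, and this operator is zero otherwise. Since $\Lambda^2/2\lambda\le\lambda/2+A$ for $u\le A$, the assertion follows.

\bigskip\noindent
Let $\gamma$ be the given closed geodesic. The theorem is a consequence of

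\begin{lemma}\label{conc}
Let $0<\rho<a/(a+b)$, and let $\gamma_h$ be the $h^\rho$--neighborhood of $\gamma$ in $M$. For all sufficiently small $h$ there are $f\in C^\infty(M)$ and $0\le T\le C\log(1/h)$ such that
$$\|f\|_2=1,\qquad\|f\|_\infty\le C,\qquad\|Hf\|_2\le Ch,$$
$$\|e^{-iTH/h}f\|_{L^2(M\setminus\gamma_h)}\le1/4,$$
with $C$ independent of $h$.
\end{lemma}

\noindent
Indeed, take $\psi\in C_c^\infty(\R)$ with $0\le\psi\le1$ and $\psi=1$ on $[-4C,4C]$. The spectral theorem gives $\|f-\psi(H/h)f\|_2\le1/4$. Hence, with $G(\tau)=e^{-iT\tau}\psi(\tau)$,
$$\|G(H/h)f\|_{L^2(\gamma_h)}\ge1/2 .$$
The set $\gamma_h$ has measure $O(h^{(d-1)\rho})$. If the means of order $\delta$ are uniformly bounded on $L^p$, then H\"older's inequality and Lemma \ref{sub} give
$$\frac12\le|\gamma_h|^\nu\,\|G(H/h)f\|_p\le C'\,h^{(d-1)\rho\nu-\delta}\,(\log(1/h))^N .$$
Letting $h\to0$ we obtain $\delta\ge(d-1)\rho\nu$, and letting $\rho\to a/(a+b)$ we obtain part a).

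\bigskip\noindent
{\bf Proof of Lemma \ref{conc}.} In this proof all norms are $L^2$ norms. Let $\Op(c)$ be a semiclassical quantization of $c\in C_c^\infty(T^*M)$, applied entrywise to vectors and matrices. Let $\varphi_t$ be the Hamiltonian flow of $(|\xi|^2-1)/2$. For symbols $c,c'$, smooth functions $w,\beta$ on $M$, a real phase $\phi$ and a time $t$, all independent of $h$, the following facts are standard \cite{Zw}:
\begin{gather}
\Op(c)\Op(c')=\Op(cc')+O(h),\qquad w\Op(c)=\Op(wc)+O(h),\label{calc}\\
\|\Op(c)\|\le\sup|c|+o(1)\qquad(c\text{ scalar}),\label{norm}\\
e^{itH/h}\Op(c)\,e^{-itH/h}=\Op(c\circ\varphi_t)+O(h),\label{egorov}\\
\Op(c)(\beta e^{i\phi/h})=c(x,d\phi(x))\,\beta e^{i\phi/h}+O(h).\label{wkb}
\end{gather}

\medskip\noindent
{\it Step 1: division of symbols.} Let $Z$ be a closed submanifold of an open set $\mathcal U\subset T^*M$. We say that $\zeta\in C_c^\infty(T^*M;\R^n)$ defines $Z$ if its zero set in $\mathcal U$ is $Z$, and the rank of $d\zeta$ on $Z$ equals the codimension of $Z$. Suppose that $\eta\in C_c^\infty(\mathcal U;\R^{n'})$ vanishes on $Z$. Then $|\eta|\le K|\zeta|$ for some $K>0$. We claim that for any such $K$ and all small $h$
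\begin{equation}\label{div}
\|\Op(\eta)u\|\le C_0K\,\|\Op(\zeta)u\|+O(h)\|u\|,
\end{equation}
where $C_0\ge1$ depends only on $n$ and $n'$.

By (\ref{calc}) and (\ref{norm}) it is enough to write $\eta=B\zeta$ with a smooth, compactly supported matrix $B$ of norm at most $2K$. By a partition of unity it is enough to do so locally. Off $Z$ take $B=\eta\zeta^{\mathsf T}/|\zeta|^2$. At a point of $Z$, let $L$ be the orthogonal projection of $\R^n$ onto the range of $d\zeta$. Then $y=L\zeta$ can be completed to local coordinates $(z,y)$ in which $Z=\{y=0\}$, and $|\partial_y\eta|\le K$ at the point in question. Near that point $B=\int_0^1\partial_y\eta(z,sy)\,ds\cdot L$ has the required properties.

\medskip\noindent
{\it Step 2: the invariant manifolds.} Let $\Gamma\subset S^*M$ be the periodic orbit over $\gamma$, and $t_0$ its period. By the stable manifold theorem $\Gamma$ has smooth local weak stable and weak unstable manifolds in $S^*M$. They have dimension $d$ and are Lagrangian in $T^*M$. Let $Z^+$ be the weak stable manifold. Let $Z^-$ be the union of the dilates of the weak unstable manifold under $(x,\xi)\mapsto(x,s\xi)$, with $s$ near $1$. Near $\Gamma$ both $Z^+$ and $Z^-$ are invariant under the flow, and they intersect transversally in $\Gamma$.

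Multiplying finitely many local defining maps by cutoffs and listing them as components, we obtain maps $\zeta^\pm$ which define $Z^\pm$ in a neighborhood $\mathcal U$ of $\Gamma$. After shrinking $\mathcal U$, the map $\zeta=(\zeta^+,\zeta^-)$ defines $\Gamma$.

Choose $\varepsilon>0$ so small that
$$\rho':=\frac{a-\varepsilon}{a+b}>\rho .$$
Along $\Gamma$, the normal space of $Z^+$ is spanned by the unstable directions and the radial direction, and the latter is fixed by $d\varphi_{t_0}$ modulo the direction of the flow. The normal space of $Z^-$ is spanned by the stable directions. Thus $d\varphi_{jt_0}$ acts on these spaces with norms at most $C_\varepsilon e^{(b+\varepsilon/2)j}$ and $C_\varepsilon e^{-(a-\varepsilon/2)j}$, respectively. We fix a large integer $j$ and put
$$\varphi=\varphi_{jt_0},\qquad L_+=e^{(b+\varepsilon)j},\qquad L_-=e^{-(a-\varepsilon)j}.$$
If $j$ is large enough, then $L_-\le1/2$. Moreover, by invariance and continuity, there is a neighborhood $\mathcal U_1\subset\mathcal U$ of $\Gamma$ with $\varphi(\mathcal U_1)\subset\mathcal U$ and
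\begin{equation}\label{rates}
C_0\,|\zeta^+\circ\varphi|\le L_+|\zeta^+|,\qquad
C_0\,|\zeta^-\circ\varphi|\le L_-|\zeta^-|\qquad\text{on }\mathcal U_1 .
\end{equation}
Here $C_0$ is the constant of (\ref{div}) for the maps $\zeta^\pm$; it does not depend on $j$.

Let $\theta_0$ be smooth, with values in $[0,1]$, equal to $1$ on $[0,3/4]$ and to $0$ on $[1,\infty)$. Put $\theta=\theta_0(|\zeta|/r)$ near $\Gamma$ and $\theta=0$ elsewhere, with $r$ so small that $\theta\in C_c^\infty(\mathcal U_1)$. On $Z^+\cap\supp\theta$ we have $\zeta^+\circ\varphi=0$ and $|\zeta^-\circ\varphi|\le r/2$ by (\ref{rates}). Therefore
\begin{equation}\label{trap}
\theta\,(1-\theta\circ\varphi)=0\qquad\text{on }Z^+ .
\end{equation}

\medskip\noindent
{\it Step 3: the initial function.} The normal Jacobi fields along $\gamma$ which correspond to $Z^+$ form a Lagrangian space of dimension $d-1$. As in the case of conjugate points, the times at which a nontrivial field of such a space vanishes are isolated. Hence near some point of $\Gamma$ the manifold $Z^+$ projects diffeomorphically to $M$. Being Lagrangian and contained in $S^*M$, it is there the graph of $d\phi$ for a real function $\phi$ with $|d\phi|=1$. Put
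$$f=\beta e^{i\phi/h},$$
where $\beta$ is a fixed smooth function with $\|\beta\|=1$, whose support is so small that $\theta=1$ on the graph over it. Then $f$ is bounded, and $\|Hf\|\le Ch$ because $|d\phi|=1$. By (\ref{wkb}),
\begin{equation}\label{start}
\|\Op(\zeta^+)f\|+\|f-\Op(\theta)f\|\le Ch .
\end{equation}

\medskip\noindent
{\it Step 4: iteration.} Let $U=e^{-ijt_0H/h}$, $v_0=f$ and $v_{k+1}=U\Op(\theta)v_k$. We estimate
$$x_k=\|\Op(\zeta^+)v_k\|,\qquad y_k=\|\Op(\zeta^-)v_k\|,\qquad z_k=\|v_k-\Op(\theta)v_k\| .$$
As long as $\|v_k\|\le2$, formulas (\ref{calc}) and (\ref{egorov}) give
\begin{align*}
\Op(\zeta^\pm)v_{k+1}&=U\Op\big(\theta\cdot(\zeta^\pm\circ\varphi)\big)v_k+O(h),\\
v_{k+1}-\Op(\theta)v_{k+1}&=U\Op\big(\theta\,(1-\theta\circ\varphi)\big)v_k+O(h).
\end{align*}
The same fixed operators occur at every step, so the remainders are uniform in $k$. From (\ref{div}), (\ref{rates}) and (\ref{trap}) we get
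$$x_{k+1}\le L_+x_k+Ch,\qquad y_{k+1}\le L_-y_k+Ch,\qquad z_{k+1}\le Cx_k+Ch .$$
Since $U$ is unitary, we also have $\|v_k-U^kf\|\le z_0+\dots+z_{k-1}$. With (\ref{start}) and $y_0\le C$ it follows that
\begin{equation}\label{iter}
x_k+z_k+\|v_k-U^kf\|\le ChL_+^k,\qquad y_k\le CL_-^k+Ch .
\end{equation}
Let $k_*$ be the integer part of $\log(1/h)/((a+b)j)$. Then
$$hL_+^{k_*}\le h^{\rho'},\qquad L_-^{k_*}\le Ch^{\rho'} .$$
By induction, (\ref{iter}) therefore keeps $\|v_k\|\le2$ for all $k\le k_*$ when $h$ is small. For $v=v_{k_*}$ and $T=k_*jt_0$ we conclude that
\begin{equation}\label{final}
\|\Op(\zeta)v\|+\|e^{-iTH/h}f-\Op(\theta)v\|\le Ch^{\rho'} .
\end{equation}

\medskip\noindent
{\it Step 5: localization in $M$.} Since $\gamma$ may intersect itself, we split $\theta$ into a finite sum of symbols $\theta_i\in C_c^\infty(\mathcal U)$ such that $\Gamma\cap\supp\theta_i$ projects into a short embedded arc of $\gamma$. In a coordinate box around this arc let $x'=0$ be the equation of a slightly longer one. Let $\sigma$ be a cutoff supported in the box and equal to $1$ on the short arc. For large $C$ the vector valued function $w_i=C(\sigma x',1-\sigma)$ satisfies $|w_i|\ge\dist(\cdot,\gamma)$ on $M$, and $w_i\theta_i$ vanishes on $\Gamma$. By (\ref{calc}), (\ref{div}) with $Z=\Gamma$, and (\ref{final}),
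$$h^\rho\,\|\Op(\theta_i)v\|_{L^2(M\setminus\gamma_h)}\le\|w_i\Op(\theta_i)v\|\le Ch^{\rho'} .$$
We sum over $i$ and use (\ref{final}) once more. This gives
$$\|e^{-iTH/h}f\|_{L^2(M\setminus\gamma_h)}\le Ch^{\rho'-\rho},$$
which is less than $1/4$ for small $h$. Lemma \ref{conc} and Theorem \ref{main} are proved.

\bigskip\noindent
{\bf Remark} 5. Only the bound for $\|f\|_\infty$ was used, and Lemma \ref{sub} holds equally for the norm of operators from $C(M)$ to $L^p(M)$. By the uniform boundedness principle, if $p>2$ and $0<\delta<(d-1)\nu a/(a+b)$, there is even a continuous function whose Riesz means of order $\delta$ are unbounded in $L^p(M)$.

\section{Necessary conditions on projective spaces}
Let $X$ be a complex or quaternionic projective space of rank one and projective dimension at least two, or the Cayley plane, with sectional curvatures in $[1,4]$. Put $\kappa=1,3,7$ in the three cases, let $d$ be the real dimension, and set
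$$D=d+\kappa .$$
The zonal eigenfunctions are the Jacobi polynomials $P_k^{(\alpha,\beta)}(\cos2t)$ in the distance $t$, with $\alpha=d/2-1$ and $\beta=(\kappa-1)/2$. Thus $D=2\alpha+2\beta+3$. Let $\Pi_k$ be the projection onto the $k$-th eigenspace; its eigenvalue is $4k(k+\alpha+\beta+1)$. No geodesic of $X$ is hyperbolic. Nevertheless the Jacobi index $\delta_0(p)$ is again too small.

\begin{theorem}\label{nec}
Let $1<p<\infty$.
\begin{itemize}
\item[a)] There is $c>0$ such that $\|\Pi_k\|_p\ge c\,k^{(D\nu-1/2)/5}$ for all $k\ge1$.
\item[b)] One has $\delta_X(p)\ge(D\nu-1/2)/5$. In particular,
$$\delta_X(p)>\delta_0(p)\qquad\text{for}\quad\frac1{2D}<\nu<\frac2{4d-\kappa}.$$
\end{itemize}
\end{theorem}

\noindent
{\bf Remark} 6. The proof uses geodesics which stay abnormally close to a submanifold for a short time, an idea going back to \cite{MS} and Sogge \cite{So99}, and Fefferman's square function argument \cite{Fe}. In view of \cite{DGGZ} some failure of the Euclidean range is to be expected. What matters here is the exponent $D$, which Section 4 shows to be exact in the complex and quaternionic cases.

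\bigskip\noindent
{\bf Proof.} Apply Lemma \ref{sub} with $\lambda^2$ equal to the $k$-th eigenvalue and with a function $G$ which has small support and satisfies $G(0)=1$. It shows that $\|\Pi_k\|_p\le Ck^\delta$ whenever the means of order $\delta$ are uniformly bounded. So b) follows from a). In a) we may take $p>2$ and $k$ large. Put
$$\lambda=2k+\alpha+\beta+1,\qquad r=\lambda^{-1/5}.$$
By the addition formula and Darboux's asymptotic formula \cite[(8.21.10)]{Sz}, the kernel of $\Pi_k$ satisfies
\begin{equation}\label{darboux}
\Pi_k(x,y)=c_k\big\{g(t)\cos(\lambda t+\tau_\alpha)+O(1/k)\big\},\qquad t=\dist(x,y),
\end{equation}
uniformly for $t$ in compact subsets of $(0,\pi/2)$. Here $c_k\approx\lambda^{(d-1)/2}$, the function $g$ is smooth and positive, and $\tau_\alpha$ is a constant.

Fix a point $o$ and a unit vector $v$ at $o$. The Jacobi operator on $v^\perp$ has orthonormal eigenvectors $E_1,\dots,E_{d-1-\kappa}$ with eigenvalue $1$ and $F_1,\dots,F_\kappa$ with eigenvalue $4$. Note that $d-1-\kappa>\kappa$. Put
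$$W=\operatorname{span}\{E_i+F_i:i\le\kappa\},\qquad V=W\oplus\operatorname{span}\{E_i:i>\kappa\}.$$
We use normal coordinates at $o$. For small $u\in V$ and $w\in W$, let $\gamma_{u,w}$ be the unit speed geodesic which starts at the point $w$ in the direction of the coordinate vector $v+u$. In a parallel frame along $\gamma_{0,0}$, the variations in $u$ and $w$ give the Jacobi fields $\sin t\,E_i$ for $i>\kappa$, and the pairs
$$\sin t\,E_i+\tfrac12\sin2t\,F_i,\qquad\cos t\,E_i+\cos2t\,F_i\qquad(i\le\kappa).$$
Each pair has determinant $-\sin^3t$. Hence the map $(t,u,w)\mapsto\gamma_{u,w}(t)$ is a diffeomorphism near $(\pi/4,0,0)$. Fix a small interval $I$ around $\pi/4$ and a small $u_0>0$ accordingly.

Let $\gamma_j$ be the geodesics whose parameters run through a lattice of mesh $r^2$ in the set $|u|\le u_0$, $|w|\le r$. Their number is comparable to $r^{\kappa-2(d-1)}$. With $x_j=\gamma_j(0)$ and a small constant $\epsilon>0$ define
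$$T_j=\{\exp_{x_j}(t\omega):\ t\in I,\ |\omega|=1,\ |\omega-\gamma_j'(0)|\le\epsilon r^2\}.$$
Let $T_j^*$ be the set of points whose Fermi coordinates $(s,x')$ along $\gamma_j$ satisfy $0\le s\le r$ and $|x'|\le\epsilon r^3$. By the diffeomorphism property the sets $T_j$ have bounded overlap, and their union has measure $O(r^\kappa)$.

The Christoffel symbols are $O(r)$ within distance $O(r)$ of $o$. Therefore $\gamma_j([0,r])$ deviates by only $O(r^3)$ from a straight segment in $\R v\oplus V$, a subspace of codimension $\kappa$. Consequently all the $T_j^*$ lie in one set $\Omega$ with
$$|\Omega|\le Cr^{d-\kappa}r^{3\kappa}=Cr^{d+2\kappa}.$$

For $x=(s,x')\in T_j^*$ and $y=\exp_{x_j}(t\omega)\in T_j$, consider $\Phi=\dist(x,y)-t+s$. Let $\omega'$ be the component of $\omega$ normal to $\gamma_j'(0)$. The smooth function $\Phi$ and its first derivatives in $(x',\omega')$ vanish at $x'=\omega'=0$, by the first variation formula. Also $\Phi=0$ when $s=0$ and $x'=0$. Thus
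$$|\Phi|\le C\big(|x'|^2+|x'||\omega'|+s|\omega'|^2\big)\le C\epsilon^2/\lambda .$$
Let $f_j(y)=e^{-i\lambda t}$ on $T_j$ and $f_j=0$ elsewhere. For $x\in T_j^*$, formula (\ref{darboux}) gives
$$\Pi_kf_j(x)=c_k\Big\{\int_{T_j}g(t)\cos(\lambda(t-s)+\tau_\alpha)\,e^{-i\lambda t}\,dy+O(\epsilon^2+r)\,|T_j|\Big\}.$$
Write the cosine as a sum of two exponentials. One of them contributes a term of modulus $\frac12\int_{T_j}g(t)\,dy$. The other contributes $O(|T_j|/\lambda)$, by an integration by parts in $t$ in polar coordinates. If $\epsilon$ is fixed small enough and $k$ is large, it follows that
$$|\Pi_kf_j|\ge c\,\lambda^{(d-1)/2}r^{2(d-1)}=c\,r^{-(d-1)/2}\qquad\text{on }T_j^* .$$
Since $|T_j^*|\approx r^{3d-2}$, summation over $j$ gives
$$\int_\Omega\sum_j|\Pi_kf_j|^2\ge c\,r^{1+\kappa}.$$
By H\"older's inequality and the Marcinkiewicz--Zygmund theorem, the left side is at most
$$C\,|\Omega|^{2\nu}\,\|\Pi_k\|_p^2\,\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p^2
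\le C\,r^{2\nu(d+2\kappa)}\,r^{\kappa(1-2\nu)}\,\|\Pi_k\|_p^2 .$$
Hence $\|\Pi_k\|_p^2\ge c\,r^{1-2D\nu}$, which is part a).

\section{A summability criterion on projective spaces}
We keep the notation of Section 3. The converse to Theorem \ref{nec} b) at order zero rests on the local smoothing theorem for the Euclidean wave equation, recently announced by OpenAI \cite[Theorem 1.1]{OAI}; see also the exposition \cite{Wa}. Its critical case states that for $D\ge2$, $q=2D/(D-1)$ and every $\varepsilon>0$,
\begin{equation}\label{ls}
\|e^{it\sqrt{-\Delta}}g\|_{L^q(\R^D\times[1,2])}\le C_\varepsilon\|g\|_{W^{\varepsilon,q}(\R^D)} .
\end{equation}
Nothing in the preceding sections depends on this result.

\begin{theorem}\label{suff}
Let $X$ be a complex or quaternionic projective space as in Section 3, and let $1<p<\infty$. The Riesz means of every positive order are uniformly bounded on $L^p(X)$ if and only if
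$$\frac{2D}{D+1}\le p\le\frac{2D}{D-1}.$$
Here $D=2n+1$ for $\mathbb{CP}^n$ and $D=4n+3$ for $\mathbb{HP}^n$.
\end{theorem}

\noindent
{\bf Remark} 7. For zonal functions the corresponding interval has $d$ in place of $D$. Thus the Jacobi multiplier criteria do not extend to all functions on $X$. We have not determined $\delta_X(p)$ for $1/(2D)<\nu<1/(d+1)$. For the Cayley plane, which has no Hopf fibration over it, we obtain only the necessity.

\bigskip\noindent
{\bf Proof.} The stated condition is $\nu\le1/(2D)$, and it is necessary by Theorem \ref{nec}. For the sufficiency, by interpolation and duality we need only consider $p=q=2D/(D-1)$. The Hopf map $S^D\to X$ is a Riemannian submersion with totally geodesic fibres. Composition with it intertwines the two Laplacians and multiplies $L^q$ norms by a constant. It is therefore enough to prove the assertion on $S^D$. This we do by conformal invariance; a similar transfer to hyperbolic space is carried out in \cite{Hy}.

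Rescaling (\ref{ls}) and summing over dyadic time intervals, we get for $0<s\le\pi$
\begin{equation}\label{ls2}
\|\cos(t\sqrt{-\Delta})g\|_{L^q(\R^D\times[-s,s])}\le Cs^{1/q}\big(\|g\|_q+s^\varepsilon\|g\|_{W^{\varepsilon,q}}\big).
\end{equation}
On $S^D$ put $A=(-\Delta+(D-1)^2/4)^{1/2}$, and let $v(\tau,\cdot)=\cos(\tau A)f$ for smooth $f$. Let $(\vartheta,\omega)$ be polar coordinates about a pole. Penrose's transformation
$$J=\cos\tau+\cos\vartheta,\qquad(t,x)=J^{-1}(\sin\tau,\ \omega\sin\vartheta),\qquad u=J^{(D-1)/2}v$$
maps the region $|\tau|+\vartheta<\pi$ onto $\R\times\R^D$. It turns $v$ into a solution $u$ of the Euclidean wave equation which is even in $t$.

Consider the set $\vartheta\le\pi/4$, $|\tau|\le\pi/2$. On it the transformation and its inverse have bounded derivatives, and $|t|\le2|\tau|$. By the finite speed of propagation, $v$ is unchanged there if we multiply $f$ by a fixed cutoff which equals $1$ for $\vartheta\le4\pi/5$ and vanishes near $\vartheta=\pi$. The initial value of $u$ then has $L^q$ and $W^{\varepsilon,q}$ norms bounded by constant multiples of those of $f$. We apply (\ref{ls2}), cover the sphere by finitely many such caps, and use H\"older's inequality in $\tau$. For $0<s\le\pi/2$ this gives
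\begin{equation}\label{ls3}
\frac1s\int_0^s\|\cos(\tau A)f\|_q\,d\tau\le C\big(\|f\|_q+s^\varepsilon\|f\|_{W^{\varepsilon,q}}\big).
\end{equation}
Since $D$ is odd, the eigenvalues $k+(D-1)/2$ of $A$ are integers, and $v(\pi-\tau,x)=\pm v(\tau,-x)$. So the integrand is even and has period $\pi$, and (\ref{ls3}) holds for all $s>0$.

Let $0<\varepsilon<\delta$ and $R\ge1$. We have
$$(1-A^2/R^2)_+^\delta=\int_0^\infty K_R(\tau)\cos(\tau A)\,d\tau,\qquad
|K_R(\tau)|\le CR\,(1+R\tau)^{-1-\delta}.$$
Splitting the integral dyadically and using (\ref{ls3}), we find
$$\|(1-A^2/R^2)_+^\delta f\|_q\le C\big(\|f\|_q+R^{-\varepsilon}\|f\|_{W^{\varepsilon,q}}\big).$$
The left side does not change if $f$ is replaced by $\psi(A/R)f$, where $\psi\in C_c^\infty(\R)$ is even and equals $1$ on $[-1,1]$. By the standard bounds for such smooth cutoffs, the right side is then at most $C\|f\|_q$. Finally, with $R^2=\lambda^2+(D-1)^2/4$,
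$$S^\delta_\lambda=(R/\lambda)^{2\delta}(1-A^2/R^2)_+^\delta .$$
This settles the case $\lambda\ge1$. For $\lambda<1$ the operator $S_\lambda^\delta$ is the projection onto the constants, and the proof is complete.

\end{document}
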